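\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Zero-cycles and cubic surfaces]{Zero-cycles on cubic surfaces and on cubic surface fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every global field and every nonarchimedean local field, we write down a smooth cubic surface with a rational point whose Chow group of zero-cycles is not generated by rational points. Over a number field, the subgroup they generate can have arbitrarily large index. We also construct, over a field of cohomological dimension 1, geometrically rational threefolds on which zero-cycles are not classified by their degree.

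\medskip\noindent
\textsc{R\'esum\'e.} Sur tout corps global ou local non archim\'edien, on donne une surface cubique lisse poss\'edant des points rationnels, mais dont le groupe de Chow des z\'ero-cycles n'est pas engendr\'e par ceux-ci. On construit aussi, sur un corps de dimension cohomologique 1, des solides g\'eom\'etriquement rationnels pour lesquels l'application degr\'e n'est pas injective.
\end{abstract}

\maketitle

\section*{Introduction}

For a projective variety $X$ over a field, we write $CH_0(X)$ for the Chow group of zero-cycles and $A_0(X)$ for the kernel of the degree map. Our starting point is a theorem of Colliot-Th\'el\`ene \cite[Theorem A (iv)]{CT83}.

\begin{theo}\label{known}
If $X$ is a smooth, projective, geometrically rational surface over a field of characteristic zero and cohomological dimension at most $1$, then $A_0(X)=0$. \qed
\end{theo}

In \cite{CT17} he deduces that, over such a field, one rational point generates $CH_0$ of a cubic hypersurface of dimension at least 2, and then that lines generate the 1-cycles of a complex cubic. One may try to go further in two directions: to the fields of arithmetic, and to varieties of higher dimension.

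Let $X$ be a smooth cubic surface with a rational point over a number field or a $p$-adic field. The finite group $A_0(X)$ need not vanish, and the question is whether rational points still generate $CH_0(X)$. They do if $X$ contains a rational line, by work of Colliot-Th\'el\`ene and Coray \cite{CTC}. In general $CH_0(X)$ is generated by the points of degrees 1 and 3 \cite[\S 3.2]{CT20}. Completing work of Coray and of Voisin, Alexeev and Schreieder \cite{AS} recently proved that a cubic surface with a zero-cycle of degree 1 has a rational point. One might hope that the cycle is always rationally equivalent to such a point. This is false, and the points of degree 3 are needed.

\begin{theo}\label{A}
Let $k$ be a global field or a nonarchimedean local field. There is a smooth cubic surface $X\subset\P^3_k$ with $X(k)\neq\emptyset$ such that $CH_0(X)$ is not generated by the points of degree at most $2$. If $k$ is local, one can choose $X$ so that the points of degree prime to $3$ do not generate it. If $k$ is a number field, the index of the subgroup generated by $X(k)$ is unbounded as $X$ varies.
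\end{theo}

Over $\Q$, and over $\Q_3$, one may take
\begin{equation}\label{example}
4x\bigl(w^2+(x+y)^2-z^2\bigr)-6xyz+y^3-y^2z+z^3=0 .
\end{equation}
This surface contains $(0:0:0:1)$. The closed point $(1:\theta:\theta^2:0)$, where $\theta^3=\theta+1$, is not rationally equivalent to any integral combination of rational points.

In the second direction, Colliot-Th\'el\`ene asked whether $A_0$ vanishes for rationally connected varieties over fields of cohomological dimension 1, and in particular over function fields of complex curves \cite[\S 11]{CT11}. For these function fields the answer is now known to be positive: see \cite{Wu}, and \cite{TX} for the related results on 1-cycles. Over general fields of cohomological dimension 1, Theorem \ref{known} fails as soon as ``surface'' is replaced by ``threefold'', even with geometric rationality kept as a hypothesis.

\begin{theo}\label{B}
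There is a field $K$ of characteristic zero and cohomological dimension $1$ with the following property. For every $m\geq1$ there is a smooth, projective, geometrically rational threefold $X$ over $K$ with $X(K)\neq\emptyset$ and $\dim_{\F_3}A_0(X)/3\geq m$.
\end{theo}

These two theorems are counterexamples. They do not decide whether R-equivalence is trivial on smooth cubic surfaces over every $C_1$ field, a question recalled in \cite{CT17} which I was unable to settle.

The surfaces of Theorem \ref{A} are given by hermitian determinants. Such representations come from Galois-stable double-sixes (see \cite{BK} for the real case), and the associated Brauer classes of order 2 are well known \cite{SD,EJ}. Evaluating Brauer classes by means of the reduction of the surface is also standard \cite{Br}. The point here is to choose a reduction in which the class can be nonzero only near three conjugate nodes. Theorem \ref{B} uses the fields built by Colliot-Th\'el\`ene and Madore \cite{CTM}, together with a degeneration into two pieces meeting along a surface of index 3. Degenerations into two pieces are used in a similar way in rationality problems, for instance in \cite{PS}.

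We use the specialization of Chow groups \cite[\S 20.3]{Fu} and the pairing $\Br(X)\times CH_0(X)\to\Br(k)$, which sends $(\alpha,Q)$ to the corestriction of $\alpha(Q)$. A projective variety \emph{has index $3$} if the greatest common divisor of the degrees of its closed points is 3.

\section{Chow group of zero-cycles of a cubic surface over a local or global field}

Let $k$ be a global or nonarchimedean local field, of any characteristic. Let $v$ be a finite place of $k$, with residue field $\F$. Choose:
\begin{itemize}
\item a polynomial $f=T^3-c_2T^2-c_1T-c_0\in k[T]$ which is $v$-integral and irreducible modulo $v$, with a root $\theta$;
\item a monic quadratic polynomial over $k$ which is $v$-integral and irreducible modulo $v$, with roots $\beta,\beta'$;
\item an element $a\in k$ with $v(a)=1$.
\end{itemize}
The extensions $L=k(\theta)$ and $k'=k(\beta)$ are separable, and $v$ is unramified and inert in both. The elements $c_0$, $\theta$, $\beta$, $\beta'$ and $\beta-\beta'$ are units above $v$. Put
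\[
s=c_0x+c_1y+c_2z,\qquad s'=c_0y+c_1z+c_2s,
\]
\[
H=\begin{pmatrix}(1+a)x&y&z\\ y&z&s+\beta w\\ z&s+\beta'w&s'\end{pmatrix}.
\]
The conjugation of $k'/k$ transposes $H$, so $\det H$ has coefficients in $k$. Let $X\subset\P^3_k$ be defined by $\det H=0$. For $f=T^3-T-1$, $\beta=\sqrt{-1}$, $a=3$ and the place $3$ of $\Q$, this is the surface \eqref{example}.

Extend $v$ to $\overline k$. Let $\theta_1=\theta,\theta_2,\theta_3$ be the roots of $f$, and let $U$ be the matrix with columns $u_j=(1,\theta_j,\theta_j^2)^t$. Its determinant is a unit. Define linear forms $\xi_j$ by $(x,y,z)^t=\sum\xi_ju_j$. Then $s=\sum\xi_j\theta_j^3$ and $s'=\sum\xi_j\theta_j^4$, whence
\begin{equation}\label{diag}
H=UDU^t+axE_{11}+wB,
\end{equation}
where $D=\operatorname{diag}(\xi_1,\xi_2,\xi_3)$, the $E_{ij}$ are the elementary matrices, and $B=\beta E_{23}+\beta'E_{32}$. At the points
\[
O=(0:0:0:1),\qquad P=(1:\theta:\theta^2:0)
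\]
the matrix $H$ equals $B$ and $u_1u_1^t+aE_{11}$ respectively. Thus $O$ is a rational point of $X$, and $P$ defines a closed point of degree 3.

\begin{lem}\label{rank}
{\rm (i)} The matrix $H$ has rank at least $2$ at every point of $\P^3(\overline k)$.

{\rm (ii)} Its reduction has rank at least $2$ at every point of $\P^3(\overline\F)$, except at the reductions of the three points $(1:\theta_j:\theta_j^2:0)$.
\end{lem}

\begin{proof}
Over either field, consider a point where the rank is at most 1. The first row of the matrix is the transpose of its first column. If this row is zero, then $x=y=z=0$ and the matrix is $wB$, which has rank 2. So it is nonzero. A matrix of rank 1 with this property is symmetric, hence $w=0$.

Over $\overline\F$ we have $a=0$, and by \eqref{diag} the rank is the number of nonzero $\xi_j$. This gives (ii).

Over $\overline k$, the vanishing of the $2\times2$ minors gives
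\[
(1+a)xz=y^2,\qquad ys=z^2,\qquad ys'=zs,\qquad zs'=s^2 .
\]
From the identity $ys'-zs=c_0(y^2-xz)+c_2(ys-z^2)$ we get $y^2=xz$. As $a\neq0$, it follows in turn that $y=0$, $z=0$, $s=0$ and $x=0$, which is absurd.
\end{proof}

\begin{prop}\label{smooth}
The scheme $X$ is a smooth cubic surface.
\end{prop}

\begin{proof}
Let $C$ be the reduction of $U^{-1}B(U^t)^{-1}$. We first check that its six off-diagonal entries are nonzero. Number the $\theta_j$ by $\Z/3$ so that the Frobenius of $\F$ sends the reduction of $\theta_j$ to that of $\theta_{j+1}$. This Frobenius transposes the reduction of $B$. It therefore sends $C_{ij}$ to $C_{j+1,i+1}$, and so permutes the six entries transitively. They are not all zero, since $C$ is not symmetric.

Suppose that $\det H$ and its partial derivatives vanish at a point $Q\in\P^3(\overline k)$. By Lemma \ref{rank}, $H(Q)$ has rank 2. Its adjugate is a nonzero multiple of $pq^t$, for nonzero column vectors $p,q$ with $H(Q)p=0$ and $q^tH(Q)=0$. The vanishing of the derivatives means that the linear form $q^tHp$ is identically zero.

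Scale $p$, $q$ and the coordinates of $Q$ so that each vector is integral with nonzero reduction. Let $p',q'$ be the reductions of $U^tp,U^tq$, and now write $D,w$ for the values at the reduction of $Q$. By \eqref{diag},
\[
p'_jq'_j=0\ \ (j=1,2,3),\qquad q'^tCp'=0,
\]
\[
(D+wC)p'=0,\qquad q'^t(D+wC)=0 .
\]
By the first equations, one of $p',q'$ has a single nonzero coordinate. After transposing and renumbering we may assume that $p'=(1,0,0)^t$ and $q'_1=0$. The equation $q'_2C_{21}+q'_3C_{31}=0$ then shows that $q'_2$ and $q'_3$ are both nonzero. From $(D+wC)p'=0$ we get $w=0$ and $\xi_1=0$. From $q'^tD=0$ we get $\xi_2=\xi_3=0$. So all coordinates of $Q$ reduce to zero, a contradiction.
\end{proof}

Let $M$ be the adjugate of $H$. It is a hermitian matrix of quadratic forms, of rank exactly 1 at every geometric point of $X$. For $e\in k'^3$, with conjugate transpose $e^*$, the quadratic form $m_e=e^*Me$ has coefficients in $k$. By polarization, the entries of $M$ are $k'$-linear combinations of the $m_e$. Hence the $m_e$ have no common zero on $X$. Since $M$ has rank 1, on $X$ we have
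\begin{equation}\label{norm}
m_e\,m_{e'}=N_{k'/k}(e^*Me') .
\end{equation}
For a linear form $\ell$ over $k$, the quaternion algebra $(k'/k,\,m_e/\ell^2)$ is an Azumaya algebra on the open set $m_e\ell\neq0$. These open sets cover $X$. By \eqref{norm}, the algebras on the nonempty ones all have the same class in $\Br(k(X))$. As $X$ is regular, this class belongs to $\Br(X)$. Call it $\alpha$. Pairing with $\alpha$ and taking the local invariant at $v$, we obtain a homomorphism
\[
\delta_v:CH_0(X)\longrightarrow\tfrac12\Z/\Z .
\]

\begin{theo}\label{local}
We have $\delta_v(P)=1/2$, while $\delta_v$ vanishes on all closed points of degree at most $2$. If $k$ is local, it vanishes on all closed points of degree prime to $3$.
\end{theo}

\begin{proof}
We may replace $k$ by its completion at $v$. The point $P$ remains a closed point of degree 3. Corestriction between local fields preserves invariants, so $\delta_v(Q)=\inv_E\alpha(Q)$ for a closed point $Q$ with residue field $E$.

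At $P$ we have $M_{33}/x^2=(1+a)\theta^2-\theta^2=a\theta^2$. This is a uniformizer of $L$, and $Lk'/L$ is the unramified quadratic extension. Hence $\delta_v(P)=1/2$.

Let $Q$ have degree prime to 3, and let $r$ be the residue degree of $E/k$. If $r$ is even, then $E$ contains $k'$ and $\alpha(Q)=0$. Suppose that $r$ is odd, so that $Ek'/E$ is an unramified quadratic extension. Choose integral coordinates for $Q$, one of which, say $\ell$, is a unit. The three exceptional points of Lemma \ref{rank} (ii) have degree 3 over $\F$, and $3\nmid r$. So the reduction of $Q$ is not one of them, and some entry $M_{ij}(Q)$ is a unit. By \eqref{norm}, $M_{ii}(Q)$ is then a unit. Thus $M_{ii}/\ell^2$ takes at $Q$ a unit value, which is a norm from $Ek'$, and $\alpha(Q)=0$.
\end{proof}

In particular the zero-cycles $P-2O$ and $P-O$, of degrees 1 and 2, are not rationally equivalent to effective cycles. This proves Theorem \ref{A} apart from its last assertion.

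For that assertion we use two known facts about a del Pezzo surface $V$ of degree 4 with a rational point over a number field $L$. The group $\Br(V)/\Br(L)$ embeds in $(\Z/2)^2$ \cite{SD}. The set $V(L)$ is dense in the set of adelic points orthogonal to $\Br(V)$ (Salberger and Skorobogatov \cite{SS}). Both properties pass to the blow-up of $V$ at a rational point, hence to every smooth cubic surface containing a line defined over $L$.

\begin{theo}\label{global}
Let $k$ be a number field and $m\geq3$. There is a smooth cubic surface $X$ over $k$ with $X(k)\neq\emptyset$ such that the quotient of $CH_0(X)$ by the classes of points of degree at most $2$ maps onto $(\Z/2)^{m-2}$.
\end{theo}

\begin{proof}
Take distinct finite places $v_1,\dots,v_m$ not above 2. By weak approximation, choose $f$, $a$ and $\beta=\sqrt d$, with $d\in k$, satisfying our hypotheses at every $v_i$. By Theorem \ref{local}, it is enough to show that the image of $\delta=(\delta_{v_1},\dots,\delta_{v_m})$ has dimension at least $m-2$ over $\F_2$.

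Since $\beta+\beta'=0$, the restriction of $\det H$ to the plane $x=0$ does not involve $w$. By \eqref{diag} it equals $(\det U)^2\xi_1\xi_2\xi_3$. So $X_L$ contains the line $x=\xi_1=0$, which is defined over $L$.

View $P$ as a point of $X(L)$, and let $v_i'$ be the unique place of $L$ above $v_i$. For $I\subset\{1,\dots,m\}$, let $A_I$ be the adelic point of $X_L$ equal to $P$ at the places $v'_i$ with $i\in I$, and to $O$ elsewhere. By reciprocity at $O$, its pairing with $\gamma\in\Br(X_L)$ is
\[
\sum_{i\in I}\inv_{v'_i}\bigl(\gamma(P)-\gamma(O)\bigr).
\]
If we identify subsets with vectors of $\F_2^m$, this defines a linear map from $\F_2^m$ to the dual of $\Br(X_L)/\Br(L)$. Its kernel has dimension at least $m-2$.

For $I$ in the kernel there is a point $Q_I\in X(L)$ as close as we wish to $A_I$ at $v'_1,\dots,v'_m$. The evaluation of $\alpha$ is locally constant. So $\inv_{v'_i}\alpha(Q_I)$ is $1/2$ for $i\in I$ and $0$ otherwise. The map $\delta$ therefore sends the direct image of $Q_I$ in $CH_0(X)$ to the vector $I$.
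\end{proof}

\section{Chow group of zero-cycles of a cubic surface fibration over a field of cohomological dimension 1}

We now change notation. Let $a,b,c$ be independent variables over $\C$, and put
\[
\Phi=x^3+ay^3+b(z^3+cw^3),\qquad \Psi=x^3+ay^3-(z^3+cw^3).
\]
Let $Y$ be the cubic surface $\Phi=0$. The next statement and its method of proof are due to Colliot-Th\'el\`ene and Madore \cite{CTM}. We include the argument because we need it for this particular equation.

\begin{prop}\label{field}
There is an extension $\kappa$ of $\C(a,b,c)$, of cohomological dimension $1$, over which $Y$ has index $3$.
\end{prop}

\begin{proof}
Call an extension $F$ of $\C(a,b,c)$ \emph{good} if $Y_F$ has index 3 and $a,b,c$ are independent in $F^*/F^{*3}$. In any extension of $\C((a))((b))((c))$ of degree prime to 3, the valuations of $1,a,b,bc$ are distinct modulo three times the value group, so $\Phi$ has no nontrivial zero. Hence $\C(a,b,c)$ is good. Goodness is preserved by finite extensions of degree prime to 3 and by increasing unions.

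Let $F$ be good. Its Galois group has three orbits on the 27 lines. They are cut out on $Y$ by $x^3+ay^3$, by $x^3+bz^3$ and by $x^3+bcw^3$. The lines generate $\Pic(Y_{\overline F})$ and have degree 1, so the Galois invariants of this group are the multiples of the hyperplane class. The Hochschild--Serre sequence then shows that $\Br(F)\to\Br(F(Y))$ is injective.

We claim that $F(S)$ is good for every nonsplit Severi--Brauer surface $S$ over $F$. Since $F$ is algebraically closed in $F(S)$, only the index needs checking. If $Y_{F(S)}$ had a closed point of degree prime to 3, there would be a smooth, projective, integral surface $Z$ over $F$ with morphisms $p:Z\to S$ and $q:Z\to Y_F$, the degree of $p$ being prime to 3.

On a projective variety of index 3, a coherent sheaf supported in dimension at most 1 has Euler characteristic divisible by 3. Indeed, by d\'evissage it suffices to treat closed points and smooth projective curves $\Gamma$ mapping to the variety, and $-2\chi(\mathcal O_\Gamma)$ is the degree of a zero-cycle on $\Gamma$. Apply this to $Rp_*\mathcal O_Z$ and $Rq_*\mathcal O_Z$. As $\chi(\mathcal O_S)=\chi(\mathcal O_Y)=1$, we find
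\[
\deg p\equiv\chi(\mathcal O_Z)\equiv\deg q\pmod 3,
\]
with $\deg q=0$ if $q$ is not dominant. Thus $F(Z)$ has degree prime to 3 over $F(Y)$. It splits $S$, so $F(Y)$ splits $S$. This contradicts the injectivity above and proves the claim.

Starting from a good field $F_n$, split all the Severi--Brauer surfaces defined over $F_n$, one after another, by adjoining function fields. Then pass to the fixed field $F_{n+1}$ of a Sylow 3-subgroup of the absolute Galois group. The union $\kappa$ of the $F_n$ is good, its absolute Galois group $G$ is a pro-3 group, and all central simple algebras of degree 3 over $\kappa$ are split. By the theorem of Merkurjev and Suslin \cite{MS}, such algebras generate $\Br(\kappa)[3]\simeq H^2(G,\Z/3)$. This group is therefore zero, and $G$ has cohomological dimension at most 1. It is not trivial, since $a$ is not a cube.
\end{proof}

Let $K=\bigcup_n\kappa((t^{1/n}))$. This field is henselian, with divisible value group and residue characteristic zero. It has the same absolute Galois group as $\kappa$, hence cohomological dimension 1.

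Fix $m\geq1$ and put $g(u)=u(u-1)\cdots(u-m)$. Let $W\subset\P^3\times\P^1$ be the closure, over $\kappa((t))$, of the hypersurface
\[
g(u)\,\Phi+t\,\Psi=0,
\]
that is,
\[
(g(u)+t)(x^3+ay^3)+(bg(u)-t)(z^3+cw^3)=0 .
\]
The polynomials $g+t$ and $bg-t$ are coprime, so $W$ is geometrically integral. For $0\leq j\leq m$, the fibre at $u=j$ is the smooth surface $\Psi=0$. Its point $(1:0:1:0)$ is a smooth rational point $O_j$ of $W$. Let $X\to W_K$ be a projective resolution of singularities which is an isomorphism over the smooth locus. We regard the $O_j$ as points of $X$. Theorem \ref{B} follows from the next statement.

\begin{theo}\label{threefold}
The threefold $X$ is geometrically rational, and the classes of $O_0,\dots,O_m$ are linearly independent in $CH_0(X)/3$.
\end{theo}

\begin{proof}
The generic fibre of $W\to\P^1$ is a smooth cubic surface containing the nine lines $x^3+ay^3=z^3+cw^3=0$. They are defined over $\overline K$, and there are two skew lines among them. So this fibre is rational over $\overline K(u)$, and $X$ is rational over $\overline K$.

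Suppose that $\sum n_jO_j$ is divisible by 3 in $CH_0(X)$. The same then holds in $CH_0(W_K)$, and hence over a subfield $K_n=\kappa((\tau))$ with $\tau^n=t$. Fix $i$. We shall construct a homomorphism $CH_0(W_{K_n})\to\Z/3$ which sends $O_i$ to 1 and the other $O_j$ to 0. This will show that $3$ divides $n_i$.

Let $\mathcal P$ be the blow-up of $\P^1_{\kappa[[\tau]]}$ at the point $u=i$ of the special fibre. Its special fibre consists of the exceptional line $\Gamma'$ and the strict transform $\Gamma''$, which meet in one $\kappa$-point $N$. Near $N$ there is a function $h$ with $(u-i)h=\tau$, and both $u-i$ and $h$ vanish at $N$.

Let $\mathcal W$ be the closure of $W_{K_n}$ in $\P^3\times\mathcal P$. It is flat and projective over $\kappa[[\tau]]$. Write $g=(u-i)g_i$. Over a neighbourhood of $N$, the scheme $\mathcal W$ satisfies the equation
\[
g_i(u)\,\Phi+(u-i)^{n-1}h^n\,\Psi=0 .
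\]
As $g_i(i)\neq0$, its fibre over $N$ is contained in $Y_\kappa$.

The special fibre $Z$ of $\mathcal W$ is the union of the inverse images $Z'$ and $Z''$ of $\Gamma'$ and $\Gamma''$. Every integral curve of $Z$ lies in $Z'$ or in $Z''$, which gives the exact sequence
\[
CH_0(Z'\cap Z'')\longrightarrow CH_0(Z')\oplus CH_0(Z'')\longrightarrow CH_0(Z)\longrightarrow0 .
\]
By Proposition \ref{field}, every zero-cycle on $Z'\cap Z''$ has degree divisible by 3. Hence $(z',z'')\mapsto\deg z'$ induces a homomorphism $CH_0(Z)\to\Z/3$. Compose it with the specialization map $CH_0(W_{K_n})\to CH_0(Z)$. The point $O_i$ specializes to a $\kappa$-point of $Z'$, and $O_j$, for $j\neq i$, specializes to a $\kappa$-point of $Z''$. The composite therefore has the required values.
\end{proof}

\begin{rema}
The points $O_0,\dots,O_m$ lie in distinct R-equivalence classes. Products of $X$ with projective spaces give examples in every dimension at least 3. The field $K$ is not $C_1$, since $Y(K)=\emptyset$, and the construction depends on this.
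\end{rema}

\end{document}
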